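# Every partially hyperbolic diffeomorphism of a non-solvable 3-manifold is accessible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hertz–Hertz–Ures Accessibility Conjecture: every $C^1$ partially hyperbolic diffeomorphism of a closed 3-manifold whose fundamental group is not virtually solvable is accessible. We make no assumption on recurrence, invariant volume, dynamical coherence or homotopy class. The proof does not use the classification of partially hyperbolic diffeomorphisms.

## 1. Introduction

A $C^1$ diffeomorphism $f$ of a closed 3-manifold $M$ is *partially hyperbolic* if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into line fields such that, for some $n\ge1$ and at every point,
$$\|Df^n|E^s\|<\min\{1,\|Df^n|E^c\|\},\qquad \max\{1,\|Df^n|E^c\|\}<\|Df^n|E^u\|.$$
The bundles $E^s$ and $E^u$ integrate uniquely to foliations, whose leaves we call $s$-leaves and $u$-leaves. The *accessibility class* of a point is the set of points that can be reached from it by finitely many $s$-arcs and $u$-arcs. The map $f$ is *accessible* if there is only one class.

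**Theorem A.** *Let $f$ be a $C^1$ partially hyperbolic diffeomorphism of a closed connected 3-manifold $M$. If $\pi_1(M)$ is not virtually solvable, then $f$ is accessible.*

This is the Hertz–Hertz–Ures Accessibility Conjecture. It originates in [HHU2] and is stated in this form in [FU3, Conjecture 2]. Combined with the solvable case, due to Hammerlindl and Shi, it identifies the obstructions to accessibility on all 3-manifolds.

**Corollary B.** *Let $f$ be a $C^{1+\alpha}$ partially hyperbolic diffeomorphism of a closed connected 3-manifold. If $f$ is not accessible, then either some closed surface is tangent to $E^s\oplus E^u$, or $f$ is an Anosov diffeomorphism of $\mathbb T^3$.*

*Proof.* By Theorem A, an iterate of $f$ lifts to a finite cover with solvable fundamental group. The lift is not accessible. By [HS, Corollary 1.5], it has a torus tangent to $E^s\oplus E^u$ or is Anosov. In the first case, project the torus. In the second case $f$ is Anosov, so the manifold is $\mathbb T^3$ by the Franks–Newhouse theorem. ∎

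### Previous results

Theorem A was known under each of the following additional hypotheses.

* Every point is nonwandering, and $M$ is hyperbolic (Fenley–Potrie [FP1]), or $f$ is a collapsed Anosov flow [FP2], or $f$ is homotopic to the identity (Feng–Ures [FU1]).
* Every point is nonwandering. This follows from [FP2] and the theorem of Fenley and Potrie [FP3] that chain-transitive systems on these manifolds are collapsed Anosov flows. It settled the Hertz–Hertz–Ures Ergodicity Conjecture.
* The map $f$ is a discretized Anosov flow [FP1], or has no periodic points [FU2].
* The map $f$ is a collapsed Anosov flow (Feng–Ures [FU3], November 2026). With [FP3], this covers all chain-transitive $f$.

Fenley, Hammerlindl and Potrie have announced a classification without chain transitivity (see [FP3]). As noted in [FU3], that announced result together with [FU3] would imply the conjecture.

Theorem A is unconditional, and its proof uses none of the results just listed. With [BW], it also gives a short new proof of the Ergodicity Conjecture on these manifolds.

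### Method

We use the key idea of Feng and Ures [FU1]. If $f$ is not accessible, there is a lamination tangent to $E^s\oplus E^u$. One regards its stable foliation as its intersection with a center-stable branching foliation, and studies that intersection at infinity in hyperbolic leaves. When the intersections of leaves are connected, information passes to nearby leaves along Thurston's non-expanding directions [FU1, §3].

In [FU1], the homotopy to the identity and the nonwandering hypothesis supply the global structure this requires. We replace them by two extremal arguments.

* Unstable arcs of **minimal** growth produce infinite product strips. A dense set of leaves contains strips with arbitrarily large balls inside them (§3). This forces the intersections to be connected (§4) and the leaves to be hyperbolic (§5).
* Unstable arcs of **maximal** growth produce a leaf with three half-planes, no two of which meet a common stable leaf (§6).

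A strip has only two sides. Carrying them along non-expanding directions into the three half-planes gives a contradiction (§7).

Comparing unstable arcs by their growth goes back to Margulis, and Hiraide [Hi] used Margulis measures to obtain product structure. Lemma 4 adapts arguments of Newhouse [N] and Mendes [Me]. The tubes of §7 are a version of the sawblades of Calegari and Dunfield [CD].

## 2. Setting

Suppose from now on that $\pi_1(M)$ is not virtually solvable and that $f$ is not accessible. Both properties pass to lifts of iterates to finite covers. We may therefore assume the following:

* $M$ and the three bundles are oriented, and $f$ preserves the orientations;
* $f$ expands $E^u$, and $f^{-1}$ expands $E^s$, by a factor at least $2$.

Fix $A\ge\|Df^{\pm1}\|$. We also write $f$ for its lifts. We write $s(x)$ and $u(x)$ for the strong leaves through $x$, and $|\alpha|$ for the length of an arc. No strong leaf is a closed curve. "Above" and "below" refer to the orientation of $E^c$.

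### Results used

**(F1)** The non-open accessibility classes form a nonempty compact invariant lamination $\Gamma$. Its leaves are $C^1$, tangent to $E^s\oplus E^u$, and saturated by both strong foliations. No recurrence is needed for this. See [HHU1, Proposition A.3] and [CHHU].

**(F2)** If a torus is tangent to $E^s\oplus E^u$, $E^s\oplus E^c$ or $E^c\oplus E^u$, then $M$ is a torus bundle over the circle. See [HHU3] and [HHU4, Theorem 1.3]. In particular, $\Gamma$ has no compact leaf.

**(F3)** There is a family of properly embedded $C^1$ planes in $\widetilde M\cong\mathbb R^3$, tangent to $E^s\oplus E^c$, called *$cs$-leaves*. The family covers $\widetilde M$ and is invariant under $f$ and $\pi_1(M)$. If $x_n\to x$ and $E_n\ni x_n$ are $cs$-leaves, a subsequence of the $E_n$ converges on compact sets to a $cs$-leaf through $x$. There is an analogous family of *$cu$-leaves*. See [BI] and [BFFP, §3].

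Each $cs$-leaf is a union of $s$-leaves. It separates $\widetilde M$, so it meets each $u$-leaf at most once. The symmetric statements hold for $cu$-leaves.

**(F4)** (Gabai; see [Li, Proposition 4.2].) A closed orientable 3-manifold containing an essential lamination by planes is $\mathbb T^3$.

**(F5)** (Candel [Can].) A compact oriented surface lamination with no invariant transverse measure has a leafwise metric of curvature $-1$ that varies continuously from leaf to leaf. As in [FP1], this applies to our $C^1$ leaves by leafwise smoothing [Cal].

### The lamination $\Lambda$

Let $\Lambda$ be minimal among the nonempty compact $f$-invariant unions of leaves of $\Gamma$. Let $\widetilde\Lambda$ be its preimage in $\widetilde M$.

If $U\subset\Lambda$ is nonempty and relatively open, minimality shows that every leaf meets some $f^k(U)$. Compactness then gives:

**(M)** There are $N$ and $D$, depending on $U$, such that every leafwise ball of radius $D$ meets $\bigcup_{|k|\le N}f^k(U)$.

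No leaf of $\Lambda$ is isolated from both sides. Indeed, such leaves form an open invariant subset of $\Lambda$. If it were nonempty, it would be all of $\Lambda$, and the leaves would be compact.

### Rectangles

A *plane of $\Lambda$* is the universal cover of a leaf of $\Lambda$. It carries two transverse foliations. By Poincaré–Bendixson theory, each $s$-leaf or $u$-leaf in it is a properly embedded line that meets any transversal at most once.

A *rectangle* is an embedded copy of $[0,1]^2$ in a plane of $\Lambda$ whose horizontal segments are $u$-arcs and whose vertical segments are $s$-arcs. We call these its *$u$-sections* and *$s$-sections*. If two $s$-leaves both cross two $u$-leaves, the four leaves bound a rectangle. Rectangles persist in nearby leaves, because they are compact and simply connected and the foliations are continuous.

There is $\eta>0$ with the following property. If all $s$-sections of a rectangle have length at most $\eta$, then any two $u$-sections satisfy
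$$|\alpha|\le\tfrac32(|\alpha'|+1).\tag{1}$$
Indeed, for small $\eta$, compactness shows that $|\alpha'|\le1$ implies $|\alpha|\le 3/2$. The general case follows by subdividing $\alpha'$.

Applying (1) to a forward iterate gives, for each $\ell$, a constant $\kappa(\ell)\ge1$ such that
$$|\alpha|\le\kappa(\ell)(|\alpha'|+1)\tag{2}$$
whenever all $s$-sections have length at most $\ell$. The same holds with $s$ and $u$ exchanged.

## 3. Strips containing large balls

A *strip* is a closed subset of a plane of $\Lambda$, homeomorphic to $[0,1]\times\mathbb R$, whose vertical lines are entire $s$-leaves and whose horizontal segments are $u$-arcs of bounded length. Its two boundary $s$-leaves are its *sides*.

Images of strips under $f^{\pm1}$ are strips. If $x$ and $y$ lie in a strip, then $u(x)\cap s(y)\ne\emptyset$.

**Lemma 1.** *A strip exists.*

*Proof.* Let $m_n\ge2^n$ be the minimum of $|f^nI|$ over all unit $u$-arcs $I\subset\Lambda$, attained at $I_n$. Pass to a subsequence with $I_n\to I$. Lift $I$ to a plane, and fix a nondegenerate arc $J=[a,b]$ in its interior.

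We claim that in any rectangle with $J$ as one $u$-side, the opposite side has length at most $2$. Suppose not. For large $n$, a nearby rectangle has one side in $I_n$ and opposite side of length greater than $2$. Its $s$-sections are bounded independently of $n$. The opposite side contains two unit arcs with disjoint interiors. Applying $f^n$ and (1) gives
$$2m_n\le\tfrac32(m_n+1),$$
which is false for large $n$.

Parametrize $s(a)$ by arclength as $a(t)$. The set of $t$ for which $u(a(t))$ meets $s(b)$ is open and nonempty. It is also closed, because the connecting $u$-arcs have length at most $2$ and $s(b)$ is closed. Hence it is all of $\mathbb R$. Since $s(a)$ is properly embedded, the connecting arcs form a strip. ∎

Call a rectangle *$R$-big* if it has a point, its *center*, from which both sections extend at least $R$ in both directions. The *size* of a rectangle is the maximal length of its sections.

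**Lemma 2.** *For each $R\ge1$ there is $\ell$ such that for each $K\ge1$ there is $R'$ with the following property. Let $Q$ be an $R'$-big rectangle of size at most $\ell'$. Then for some integer $0\le t\le\log_2\ell'$ there is an $R$-big rectangle $Q'\subset f^tQ$ of size at most $\ell$, such that every $u$-arc of length at most $K$ starting in $Q'$ lies in $f^tQ$.*

*The same holds with $u$ replaced by $s$ and $f$ by $f^{-1}$.*

*Proof.* Put
$$\kappa=\kappa(2AR),\qquad r=\kappa\cdot(R+1),\qquad \ell=\max\{2AR,\ \kappa\cdot(2r+1)\},$$
$$W=r+\kappa\cdot(K+1),\qquad R'=2W.$$
Let $x_0$ be the center of $Q$, and let $\alpha$ be the $u$-section through it. Let $Q^+$ be one of the two rectangles into which $\alpha$ cuts $Q$. For $y\in\alpha$, let $b_t(y)$ be the length of the $s$-section of $f^tQ^+$ through $f^ty$. Then $b_0(x_0)\ge2R$.

Suppose $x_t\in\alpha$ has been chosen with $b_t(x_t)\ge2R$. Look for $y\in\alpha$ with
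$$|f^t[x_t,y]|\le W\qquad\text{and}\qquad b_t(y)\ge2AR.$$
If there is one, set $x_{t+1}=y$; then $b_{t+1}(x_{t+1})\ge2R$. Otherwise stop.

Since $\sum_t2^{-t}W=R'$, the arc of radius $W$ about $f^tx_t$ always lies in $f^t\alpha$. Since $b_t\le2^{-t}\ell'$, the process stops at some $t\le\log_2\ell'$.

At that time, consider the part of $f^tQ^+$ over the arc of radius $W$ about $f^tx_t$. All its $s$-sections have length at most $2AR$, and the middle one has length at least $2R$. Let $Q'$ be the part over the arc of radius $r$.

By (2), $Q'$ has size at most $\ell$, and each of its $u$-sections extends at least $r/\kappa-1=R$ on both sides of the middle $s$-section. So $Q'$ is $R$-big. Again by (2), each $u$-section continues inside $f^tQ$ for at least $(W-r)/\kappa-1=K$ beyond both ends. ∎

**Proposition 3.** *Let $U\subset\Lambda$ be nonempty and open, and let $D>0$. There is a point $x$ in a plane of $\Lambda$, lying over $U$, such that the leafwise ball $B(x,D)$ is contained in a strip.*

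*Proof.* Let $w$ be a word in the letters $s,u$. A *$(w,K)$-path* is a concatenation of arcs of length at most $K$ whose types are the successive letters of $w$. Arcs of length zero are allowed. We prove the following statement by induction on the length of $w$.

> $P(w)$: For every $R\ge1$ there is $\ell$ such that, for every $K\ge1$, there are a strip $S$ and an $R$-big rectangle $Q\subset S$ of size at most $\ell$ for which every $(w,K)$-path starting in $Q$ stays in $S$.

For the empty word, a sufficiently high forward iterate of the strip from Lemma 1 contains an $R$-big rectangle. Let $\ell$ be its size.

Assume $P(w)$. We prove $P(uw)$ by making choices in the following order.

1. Given $R$, take $\ell$ from Lemma 2.
2. Given $K$, take $R'$ from Lemma 2.
3. Let $\ell'$ be the size bound that $P(w)$ provides for $R'$.
4. Take $S$ and $Q$ from $P(w)$, with parameters $R'$ and $K'=KA^{\log_2\ell'}$.

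Lemma 2 gives $t$ and $Q'\subset f^tQ$. The first arc of a $(uw,K)$-path starting in $Q'$ stays in $f^tQ$. The rest pulls back under $f^t$ to a $(w,K')$-path starting in $Q$. So the whole path lies in the strip $f^tS$. This proves $P(uw)$, and the proof of $P(sw)$ is symmetric.

By uniform local product structure, for each $D'$ there is $j$ such that points at leafwise distance at most $D'$ are joined by a $((su)^j,1)$-path. Hence strips contain balls of arbitrarily large radius $D'$.

Take $N$ and $D_0$ from (M) for $U$. Within distance $D_0$ of the center of such a ball there is a point $y$ with $f^{-k}y$ over $U$, for some $|k|\le N$. The ball of radius $A^{-N}(D'-D_0)$ about $f^{-k}y$ lies in a strip. Take $D'$ large. ∎

## 4. Intersections with center-stable leaves are connected

We first deal with the gaps of $\Lambda$. A *center ray* is a unit-speed ray tangent to $E^c$. There may be many from a given point.

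**Lemma 4.** *Let $L$ be a leaf of $\widetilde\Lambda$ that is isolated from above. There are a leaf $L^+$ and a closed totally disconnected set $X_L\subset L$ such that every positive center ray starting in $L\setminus X_L$ returns to $\widetilde\Lambda$, and first does so in $L^+$.*

*Proof.* Call $x\in L$ *good* if all positive center rays from $x$ return to $\widetilde\Lambda$, with all first returns in a single leaf. Let $X_L$ be the set of points of $L$ that are not good.

If $x_n\to x$ in $L$, any sequence of center rays from the $x_n$ has a subsequence converging to a center ray from $x$. The first return of the limit ray, when it exists, is a transverse crossing of a plaque isolated from below. Nearby rays therefore first return in the same plaque. So the good set is open, and the return leaf is locally constant on it.

A closed totally disconnected set does not separate a connected surface. It thus suffices to show that $X_L$ is totally disconnected.

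*Step 1: compactness.* Let $X\subset\Lambda$ be the union of the projections of all the sets $X_L$. It is $f$-invariant. Cover $\Lambda$ by finitely many compact lamination boxes, each contained in the interior of a larger box. In each box, all but finitely many gaps between consecutive plaques are so thin that every center ray crosses them inside the larger box. Hence $X$ lies in finitely many compact plaques.

It follows that a leaf $B$ of $\Lambda$ meeting $X$ is invariant under some iterate $g=f^m$ with $m\geq1$. Moreover, $X\cap B$ is compact in the leaf topology. We work in that topology for the rest of the proof.

*Step 2: a continuum yields an entire strong leaf.* Suppose $X\cap B$ contains a nondegenerate continuum. It then contains one inside a product box of $B$.

If this continuum is an $s$-arc, its backward iterates accumulate on an entire $s$-leaf contained in $X\cap B$. Otherwise it projects along short $s$-arcs onto a nondegenerate $u$-arc $J$. The arcs $g^nJ$ become arbitrarily long and approach $X\cap B$ uniformly, so $X\cap B$ contains an entire $u$-leaf. The remaining argument is symmetric under replacing $g$ by $g^{-1}$, so we assume the second case.

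Let $Y$ be the frontier in $B$ of the union of all $u$-leaves contained in $X\cap B$. It is compact, nowhere dense, $g$-invariant and $u$-saturated. It is nonempty because $B$ is connected and noncompact.

*Step 3: no such $Y$ exists.* Call a positively oriented $s$-arc a *bridge* if it meets $Y$ exactly in its two endpoints. A $u$-leaf in $Y$ crosses some short $s$-arc infinitely often, and $Y$ contains no $s$-arc. So there is a bridge $\sigma=[a,b]$.

Let $Z$ be the set of initial points of bridges of length at least $1$. Covering $Y$ by finitely many product boxes shows that $Z$ lies in finitely many compact $u$-arcs. Since $g^{-n}a\in Z$ for all large $n$, the leaf $u(a)$ is periodic. Replace $g$ by a power that preserves it. Then $g$ expands $u(a)$ away from a unique fixed point.

Slide $\sigma$ slightly along $u$-leaves, so that $a$ is not that fixed point. Then replace $\sigma$ by a high forward iterate. We may now assume that the $u$-arc $[a,ga]$ misses $Z$.

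Pass to the universal cover of $B$, and lift $g$ so that it preserves $u(a)$. Slide $\sigma$ along $[a,ga]$, keeping its other endpoint on $u(b)$. It remains a bridge, because $Y$ is $u$-saturated. Its length stays below $1$, because $[a,ga]$ misses $Z$. So the sliding continues all the way to $ga$, where it gives the unique bridge starting at $ga$, namely $g\sigma$.

Thus $g$ acts on the compact interval of $u$-leaves that meet $\sigma$, as an increasing homeomorphism fixing both endpoints. Every $g$-invariant $u$-leaf contains a fixed point of $g$. The $s$-leaf through that point shows that the $u$-leaf is an attracting fixed point of this action. But an increasing homeomorphism of a nondegenerate compact interval cannot have only attracting fixed points. ∎

If $L$ is not isolated from above, put $L^+=L$. In both cases $L^+$ is not isolated from above, since no leaf is isolated from both sides. Define $L^-$ symmetrically.

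**Proposition 5.** *Let $L$ be a leaf of $\widetilde\Lambda$.*

*(a) If a $cs$-leaf $E$ meets $L$, then $L\cap E$ is a single $s$-leaf.*

*(b) Suppose $p_n\to p\in L$ and $q_n\to q\in L$, with $q_n\in s(p_n)$. Then $q\in s(p)$, and the $s$-arcs $[p_n,q_n]$ have bounded length.*

*Proof.* We begin with an observation.

> $(*)$ Let $p,q$ lie in a leaf of $\widetilde\Lambda$ that is not isolated from a given side. Let $c_p,c_q$ be center curves through them. Then there are $p'\in c_p$ and $q'\in c_q$, on that side and arbitrarily close to $p$ and $q$, with $u(p')\cap s(q')\ne\emptyset$.

To see this, fix a leafwise path from $p$ to $q$. It lifts to paths of bounded length from $c_p$ to $c_q$ in all nearby leaves. Apply Proposition 3 to the open set formed by the plaques near $p$ on the given side. One of the lifted paths then comes from a path inside a strip, which proves $(*)$.

(a) Let $p,q\in L\cap E$. The leaf $L$ is isolated from at most one side. If it is, move $p$ and $q$ along their $s$-leaves so that they avoid the exceptional set of Lemma 4.

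By Peano's theorem, there are complete center curves $c_p,c_q\subset E$ through $p$ and $q$. Let $p^\pm\in c_p\cap L^\pm$ and $q^\pm\in c_q\cap L^\pm$ be the first returns given by Lemma 4. When $L^\pm=L$, we take $p^\pm=p$ and $q^\pm=q$.

Apply $(*)$ above $L^+$ to obtain $p',q'$ and a point $z\in u(p')\cap s(q')$. Both $p'$ and $z$ lie in $E\cap u(p')$, so they coincide. Thus $s(p')=s(q')$. In the same way we find $p'',q''$ just below $p^-,q^-$ with $s(p'')=s(q'')$.

The arcs $[p'',p']\subset c_p$ and $[q'',q']\subset c_q$ are transversals to the $s$-foliation of the plane $E$, and they join the same two $s$-leaves. Any $s$-leaf crossing the interior of one arc separates these two leaves, so it crosses the other arc. Hence $s$-holonomy in $E$ is a homeomorphism between the two arcs.

Letting $p',q'$ tend to $p^+,q^+$ shows that this holonomy sends $p^+$ to $q^+$. Likewise it sends $p^-$ to $q^-$. At least one of these pairs is $(p,q)$, so $s(p)=s(q)$.

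(b) Choose $cs$-leaves $E_n\supset s(p_n)$. Along a subsequence, they converge to $E\ni p$ when based at $p_n$, and to $E'\ni q$ when based at $q_n$.

Apply $(*)$ with $c_p\subset E$ and $c_q\subset E'$, and let $z\in u(p')\cap s(q')$. The leaf $u(p')$ crosses $E$ at $p'$ and $E'$ at $z$. It therefore crosses $E_n$ at points tending to $p'$, and at points tending to $z$. It crosses $E_n$ only once, so $p'=z\in E'$. Letting $p'\to p$ gives $p\in E'$. By (a), $q\in s(p)$.

By continuity, an $s$-arc of bounded length from $p_n$ ends at a point tending to $q$. Slightly extended, this arc crosses a $cu$-leaf through $q_n$. The only point of $s(p_n)$ on that $cu$-leaf is $q_n$. This bounds the length of $[p_n,q_n]$. ∎

## 5. The leaves are hyperbolic

**Lemma 6.**

*(a) A leaf of $\widetilde\Lambda$ meets a sufficiently small lamination box in at most one plaque.*

*(b) Every leaf of $\widetilde\Lambda$ is simply connected.*

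*(c) Every leaf of $\Lambda$ is a plane or an annulus, and some leaf is an annulus.*

*Proof.* (a) Two plaques of the same leaf in a small box would be joined by a short center arc inside a $cs$-leaf $E$. By Proposition 5(a), this transversal would meet one $s$-leaf of the plane $E$ twice, which is impossible.

(b) Let $L$ be a leaf. For an open $u$-arc $J\subset L$, let $V(J)$ be the union of the $s$-leaves through $J$. Each of them meets $J$ once, so $V(J)$ is an open subset of $L$ homeomorphic to $J\times\mathbb R$.

By Proposition 5(a), for $y\in J$ the leaf $s(y)$ separates the two components of $J\setminus\{y\}$ in $L$. Hence $V\cap V(J)$ is connected whenever $V\subset L$ is open, connected and $s$-saturated. By van Kampen's theorem and induction, every connected finite union of sets $V(J)$ is simply connected. Every loop in $L$ lies in such a union.

(c) Let $B$ be a leaf of $\Lambda$, covered by $L$. The space of $s$-leaves of the plane $L$ is a simply connected 1-manifold. It is Hausdorff by Proposition 5(b), so it is a line. The group $\pi_1(B)$ acts freely on this line, because no $s$-leaf in $M$ is closed. By Hölder's theorem, $\pi_1(B)$ is abelian. Since $B$ is orientable and noncompact, it is a plane or an annulus.

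Suppose all leaves are planes. Then $\Lambda$ is essential, for the following reasons.

* It has no compact leaves.
* Its boundary leaves are incompressible, since they are planes.
* Its transverse orientation excludes end-compressing monogons.
* Its complementary regions are irreducible. Indeed, $M$ is irreducible, and a ball cannot contain a leaf of $\Lambda$, since lifted leaves are unbounded by (a).

By (F4), $M=\mathbb T^3$, contrary to our hypothesis. ∎

From now on we identify the planes of $\Lambda$ with the leaves of $\widetilde\Lambda$.

**Lemma 7.** *The lamination $\Lambda$ has no nonzero invariant transverse measure.*

*Proof.* Suppose $\nu$ is one. If the numbers $a_k>0$ decrease fast enough as $|k|\to\infty$, then $\sum_{k\in\mathbb Z}a_kf^k_*\nu$ is also an invariant transverse measure. Its support is $f$-invariant, so it equals $\Lambda$.

It follows that the holonomy germ $h$ of any leafwise loop is trivial. Indeed, $h$ is increasing, fixes the base point and preserves a measure of full support. If $h(y)\ne y$, then no point of $\Lambda$ lies between $y$ and $h(y)$. These two points lie on the same leaf, which would then be isolated from both sides.

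Take an essential loop in an annular leaf. It is essential in $M$ by Lemma 6(b), and it lifts to closed loops of bounded length in all nearby leaves. By (M), every point of $\Lambda$ lies on an essential leafwise loop of uniformly bounded length. So all leaves are annuli.

An essential loop in an annulus, put in general position, contains a simple subloop representing a generator. Hence there is $D$ such that, for every leaf $L$ of $\widetilde\Lambda$, a generator $\gamma_L$ of its stabilizer moves every point of $L$ a leafwise distance less than $D$.

By Proposition 3, there is a point $x$ in a leaf $L$ such that $x$ and $\gamma_Lx$ lie in one strip. Let $z\in s(x)\cap u(\gamma_Lx)$. We have $z\ne x$, since otherwise $u(x)$ would project to a closed curve.

As $n\to\infty$, the leafwise distance from $f^{-n}z$ to $f^{-n}(\gamma_Lx)$ tends to $0$. The leafwise distance from $f^{-n}(\gamma_Lx)$ to $f^{-n}x$ is less than $D$. So the $s$-arcs $f^{-n}[x,z]$ have lengths tending to infinity, while their endpoints stay at bounded leafwise distance. After applying deck transformations and passing to a subsequence, the endpoints converge to two points of one leaf. This contradicts Proposition 5(b). ∎

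By (F5), the leaves of $\widetilde\Lambda$ carry a $\pi_1(M)$-invariant, continuously varying metric in which each is isometric to $\mathbb H^2$. From now on, $d$, balls and geodesics in leaves refer to this metric. Lengths of strong arcs keep their previous meaning.

By compactness, $d$ is uniformly quasi-isometric to the previous leafwise distance, and $f$ acts by uniform quasi-isometries between leaves. In particular, (M) and Proposition 3 remain valid. Continuity of the metric gives:

**(C)** Suppose $x_n\to x$, with $x_n$ in the leaf $L_n$ and $x$ in the leaf $L$. Along a subsequence, there are isometries $L\to L_n$ that send $x$ to $x_n$ and converge, uniformly on compact sets, to the inclusion $L\to\widetilde M$.

## 6. A leaf with three separated half-planes

Define
$$V_n=\sup\{d(f^nx,f^ny):\ x,y\text{ in one leaf of }\widetilde\Lambda,\ d(x,y)\le1\}.$$
Then $V_0=1$. Subdividing a geodesic gives $d(f^nx,f^ny)\le V_n\,(d(x,y)+1)$ for all $x,y$ in one leaf. In this section, $C$ denotes constants that depend only on $f$ and $\Lambda$.

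**Lemma 8.** *We have $2^k\le C(V_k+1)$ for all $k\geq0$.*

*Proof.* Let $G_n$ be the maximum of $|f^nI|$ over unit $u$-arcs $I\subset\Lambda$, attained at $I_n$. Then $G_n\ge2^kG_{n-k}$ for $n\ge k$. Choose lifts and a subsequence such that $I_n\to I$.

Fix $k$. The geodesic joining the endpoints of $f^kI$ has length at most $CV_k$. Every $s$-leaf through $f^kI$ meets this geodesic, because it contains an endpoint or separates the two endpoints. Cover the geodesic by small product boxes. This gives unit $u$-arcs $J_1,\dots,J_N$, with $N\le C(V_k+1)$, such that every $s$-leaf through $f^kI$ meets the interior of some $J_i$.

By compactness, $f^kI$ can be cut into finitely many arcs, say $m$, each carried by $s$-holonomy into the interior of some $J_i$. For large $n$, the same holds for $f^kI_n$ and unit arcs $J_i^n$ near $J_i$ in its leaf. The number $m$ and the bound on the lengths of the connecting $s$-arcs do not depend on $n$.

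Images lying in the same $J_i^n$ have disjoint interiors, because an $s$-leaf meets $f^kI_n$ at most once. Applying $f^{n-k}$ and (1), we get for large $n$
$$2^kG_{n-k}\le G_n\le\tfrac32\,(NG_{n-k}+m).$$
Divide by $G_{n-k}$ and let $n\to\infty$. This gives $2^k\le\frac32N$. ∎

**Proposition 9.** *Some leaf $L$ of $\widetilde\Lambda$ contains three open hyperbolic half-planes $H_1,H_2,H_3$ such that no $s$-leaf meets two of them.*

*Proof.* Let $\theta=3/2$. By Lemma 8, $V_n\theta^{-n}\to\infty$. So there are infinitely many $n$ at which this sequence exceeds all its earlier values. For such $n$,
$$V_{n-j}\le\theta^{-j}V_n\qquad(0\le j\le n).$$

Fix such an $n$. Choose $x,y$ in one leaf with $d(x,y)\le1$ and $d(f^nx,f^ny)\ge0.9\,V_n$. On that leaf define
$$\varphi(z)=\frac{d(f^nx,f^nz)-d(f^ny,f^nz)}{V_n}.$$
Then $\varphi(x)\le-0.9$ and $\varphi(y)\ge0.9$. For $0\le j\le n$,
$$|\varphi(z)-\varphi(z')|\le\frac{2\,d(f^nz,f^nz')}{V_n}\le2\theta^{-j}\bigl(d(f^jz,f^jz')+1\bigr).\tag{3}$$

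Let $\beta_j$ be the geodesic segment $[f^jx,f^jy]$. Given $z$, define $z_j$ by requiring that $f^jz_j$ be the point of $\beta_j$ nearest to $f^jz$. This point lies within a universal distance of all three sides of the triangle with vertices $f^jx,f^jy,f^jz$.

The points within a given distance of all three sides of a hyperbolic triangle form a set of uniformly bounded diameter. Since $f$ is a uniform quasi-isometry, the Morse lemma therefore gives
$$d(f^{j+1}z_j,\,f^{j+1}z_{j+1})\le C.$$
By (3), $|\varphi(z_j)-\varphi(z_{j+1})|\le C\theta^{-j}$.

The geodesics from $f^nz$ to $f^nx$ and to $f^ny$ both pass within a universal distance of $f^nz_n$. Hence $|\varphi(z)-\varphi(z_n)|\le C/V_n\le C\theta^{-n}$. Summing these estimates gives
$$|\varphi(z)-\varphi(z_k)|\le C_0\theta^{-k}\qquad(0\le k\le n),\tag{4}$$
where $C_0$ is independent of $n$, $k$ and $z$.

Fix $k$ with $(C_0+4)\theta^{-k}<0.1$, and take $n\ge k$. Choose points $w_1,w_2,w_3\in\beta_k$ at which $\varphi\circ f^{-k}$ takes the values $-\frac12,0,\frac12$. By (3), the segment of radius $1$ about $w_i$ lies in the interior of $\beta_k$.

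The set of points whose nearest point on $\beta_k$ lies in this segment contains an open half-plane $H_i^n$, at universally bounded distance from $w_i$. By (3) and (4), on $H_i^n$ the function $\varphi\circ f^{-k}$ is within $0.1$ of its value at $w_i$.

Suppose an $s$-arc joins two of the half-planes $H_i^n$. By the first inequality in (3), its image under $f^{n-k}$ has endpoints at distance at least $0.15\,V_n$. Since $f$ contracts $s$-arcs, the infimum of the lengths of such $s$-arcs tends to infinity with $n$.

All three half-planes come within distance $V_k+C$ of $f^kx$, and $k$ is fixed. Apply deck transformations and pass to a subsequence so that the points $f^kx$ converge as $n\to\infty$. By (C), we may assume that the half-planes converge to open half-planes $H_i$ in a leaf $L$.

An $s$-arc joining two of the $H_i$ would give $s$-arcs of bounded length joining the corresponding $H_i^n$ for large $n$. We have just excluded this. ∎

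## 7. Proof of Theorem A

### Tubes of non-expanding rays

By Lemma 6(c), some leaf of $\Lambda$ is an annulus. The leafwise injectivity radius is bounded below, so this annulus has no cusp and contains a closed geodesic $c$. Parametrize $c$ periodically by arclength. The leaf is accumulated from at least one side, say from above.

Using a fixed transverse vector field, erect short positive transversals along $c$. Identify the transversal at $c(0)$ with an interval starting at $0$, and let $h$ be the holonomy of $\Lambda$ around $c$.

Take a small $\tau_0>0$ corresponding to a point of $\Lambda$. After reversing $c$ if necessary, $h(\tau_0)\le\tau_0$. Let $T=\Lambda\cap(0,\tau_0)$, which is nonempty. For every $\tau\in T$, the ray $c|_{[0,\infty)}$ then lifts along the transversals, for all time, to the leaf through $\tau$.

Lift this family to $\widetilde M$. We obtain leafwise rays $(\rho_\tau)_{\tau\in T}$ with $\rho_\tau(t)$ uniformly close to $\tilde c(t)$. If $\tau_0$ is small enough, they have two further properties.

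* They are uniform quasi-geodesics in their leaves. Indeed, by (C), they distort distances by at most $1$ on parameter intervals of any prescribed length, and the local-to-global principle for quasi-geodesics in $\mathbb H^2$ applies.
* Any $cs$-leaf through $\rho_{\tau'}(t)$ crosses the unit $u$-arc centered at $\rho_\tau(t)$, for all $\tau,\tau'\in T$. This follows from uniform transversality.

Take $N$ from (M) for an open set of plaques through $T$. A *tube* is one of the families $(\gamma f^k\rho_\tau)_{\tau\in T}$, indexed by $\gamma\in\pi_1(M)$ and $|k|\le N$. There are constants $D$ and $C_1$ for which the following hold.

**(T1)** All rays of all tubes are uniform quasi-geodesics. A tube has at most one ray in each leaf. Every leafwise ball of radius $D$ contains the initial point of a ray of some tube.

**(T2)** Let $\rho\subset L$ and $\rho'\subset L'$ be rays of one tube. Any $cs$-leaf meeting $\rho'$ meets the $C_1$-neighborhood of $\rho$ in $L$.

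**(T3)** Let $Z\subset\widetilde M$ have diameter at most $b$. At most $C(b)(t+1)$ tubes have a ray that meets $Z$ during the parameter interval $[0,t]$.

Property (T1) follows from the construction, Lemma 6(a) and (M). Property (T2) follows from the construction and the invariance of the family of $cs$-leaves. For (T3), note that the part of a tube over a unit parameter interval has uniformly bounded diameter, and that $\pi_1(M)$ acts properly and cocompactly on $\widetilde M$.

### The contradiction

Take $L,H_1,H_2,H_3$ from Proposition 9, and fix a point $o_i$ on the boundary geodesic of each $H_i$. Let $r$ be large. All constants below, including those implicit in $O(r)$, are independent of $r$.

**Step 1: exponentially many tubes stay in each half-plane.** Consider the sector at $o_i$ of radius $r$ and half-angle $\pi/4$ about the inward normal to $H_i$. It contains at least $c_0e^r$ disjoint balls of radius $D$, for some $c_0>0$. By (T1), at least $c_0e^r$ tubes have a ray in $L$ starting in this sector.

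By the Morse lemma, there is $R_0$ with the following property. If one of these rays avoids $B(o_i,R_0)$, then its $C_1$-neighborhood subtends an angle less than $\pi/4$ at $o_i$, and hence lies in $H_i$.

A ray from the sector that meets $B(o_i,R_0)$ does so at a parameter $O(r)$. By (T3), only $O(r)$ tubes have such a ray.

For large $r$ we can therefore choose a finite set $\mathcal T_i$ of at least $c_0e^r/2$ tubes with this property: each has a ray in $L$ that starts within distance $r$ of $o_i$ and whose $C_1$-neighborhood lies in $H_i$.

**Step 2: pass to a nearby leaf with a large strip.** Put $r'=r+1+\max_i d(o_1,o_i)$. The sets $\mathcal T_i$ are finite, and $T$ is relatively open in a transversal of $\Lambda$. So there is a neighborhood $U$ of $o_1$ in $\widetilde\Lambda$ with the following property. For every $x'\in U$, the leaf through $x'$ contains a ray of every tube in $\mathcal T_1\cup\mathcal T_2\cup\mathcal T_3$, and all these rays start in $B(x',r')$.

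By Proposition 3, we can choose $x'\in U$ so that $B(x',r')$ lies in a strip $S$. Let $L'$ be the leaf through $x'$.

**Step 3: only $O(r)$ of these rays stay in $S$.** A proper ray contained in $S$ crosses all $u$-sections sufficiently far out in one of the two ends of $S$. These sections have bounded length. Thus two quasi-geodesic rays going out the same end come within bounded distance of each other arbitrarily far out, and so they have the same ideal endpoint. The rays that stay in $S$ therefore have at most two ideal endpoints in total.

Let $\xi$ be one of these endpoints. Let $w$ be the point at distance $r'+2$ from $x'$ on the geodesic ray $[x',\xi)$. By thinness of triangles and the Morse lemma, a ray of a tube that starts in $B(x',r')$ and converges to $\xi$ passes within a uniform distance of $w$. It does so at a parameter $O(r)$.

By (T3), only $O(r)$ tubes have such a ray. The constants here do not depend on $L'$ or $S$.

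**Step 4: three half-planes and two sides.** Choose $r$ so large that $c_0e^r/2$ exceeds the bound from Step 3. Then each $\mathcal T_i$ contains a tube whose ray in $L'$ starts in $S$ and leaves $S$. This ray meets a side of $S$.

Since $S$ has two sides, the rays chosen for two distinct indices $i,j$ meet the same side $\sigma$. Let $E$ be a $cs$-leaf containing the $s$-leaf $\sigma$. By (T2) and Step 1, $E\cap L$ meets both $H_i$ and $H_j$. By Proposition 5(a), $E\cap L$ is a single $s$-leaf. This contradicts Proposition 9.

Hence $f$ is accessible, and Theorem A is proved. ∎
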